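\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\qc}{\chi_{qc}}

\title{The certifiable chromatic number of a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For large $d$ the chromatic number of $G(n,d/n)$ is about $d/(2\log d)$, while semidefinite programming certifies only that it is at least about $\frac12\sqrt d$. We prove that sum-of-squares proofs of degree linear in $n$ cannot certify more than about $2\sqrt d$. We also prove that the quantum chromatic number of $G(n,d/n)$, in the commuting-operator model, lies between the same two bounds.
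\end{abstract}

\section{Introduction}

Write $G(n,p)$ for the random graph on $n$ vertices in which each pair is an edge independently with probability $p$. Our subject is the sparse case $p=d/n$, where the chromatic number is known with great precision. Achlioptas and Naor~\cite{AN} proved that if $k_d$ is the least integer $k$ with $d<2k\log k$, then $\chi(G(n,d/n))$ is $k_d$ or $k_d+1$ with probability tending to $1$. For large $d$ this is about $d/(2\log d)$.

The lower bound in their theorem is a union bound over all $k^n$ assignments of colors. It gives no short proof that the graph at hand needs so many colors. The lower bounds known to be verifiable in polynomial time, such as the Lov\'asz theta function, are only of order $\sqrt d$~\cite{CO,BKM}. Whether substantially more can be certified is a long-standing question. Its natural testing ground is the sum-of-squares hierarchy, which begins with the theta function and ends with the chromatic number.

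A $k$-coloring of $G=(V,E)$ is a common zero of the polynomials
\begin{equation}\label{eq:axioms}
x_{v,c}^2-x_{v,c},\qquad x_{v,c}x_{v,c'},\qquad \sum_{c=1}^k x_{v,c}-1,\qquad x_{u,c}x_{v,c},
\end{equation}
where $v\in V$, $c\ne c'$ and $uv\in E$. A \emph{refutation of degree $t$} is an identity $-1=\sum_i p_i^2+\sum_j g_jh_j$, in which each $h_j$ is one of the polynomials~\eqref{eq:axioms} and every summand has degree at most $t$. The dual object is a \emph{pseudo-coloring of degree $t$}. This is a linear functional $\pE$ on real polynomials of degree at most $t$ such that $\pE 1=1$, $\pE[p^2]\ge0$ when $\deg p\le t/2$, and $\pE[gh]=0$ when $h$ is in~\eqref{eq:axioms} and $\deg gh\le t$. A pseudo-coloring clearly excludes a refutation of the same degree. Let $\chi_t(G)$ be the least $k$ for which a pseudo-coloring of degree $t$ exists. Our main result finds the order of $\chi_t$ for all degrees up to a constant fraction of $n$.

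\begin{theorem}\label{thm:sos}
For every $\e>0$ there is $d_0$ with the following property. If $d\ge d_0$ is fixed, then with probability tending to $1$ as $n\to\infty$,
$$
\left(\tfrac12-\e\right)\sqrt d\;\le\;\chi_t(G(n,d/n))\;\le\;(2+\e)\sqrt d
\qquad\text{for all } 2\le t\le n/d^{40}.
$$
The upper bound also holds when $d$ depends on $n$ and $d_0\le d\le n^{1/40}$.
\end{theorem}

The lower bound was known, and the upper bound is new. It says that for large $k$ and $2k\log k<d<(\frac14-\e)k^2$ the random graph is not $k$-colorable, yet every sum-of-squares proof of this fact has degree $\Omega(n)$. By the size--degree tradeoff of~\cite{AH}, every such proof has $2^{\Omega(n)}$ monomials. Restricting the pseudo-coloring to its largest color class, we also see that in degree $n/d^{40}$ one cannot certify an upper bound below $n/((2+\e)\sqrt d)$ on the independence number.

The same construction determines the order of a second invariant. Let $\qc(G)$ be the least $k$ for which some unital $C^*$-algebra with a tracial state contains projections $P_{v,c}$ with
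$$
\sum_{c=1}^kP_{v,c}=1\quad(v\in V),\qquad P_{u,c}P_{v,c}=0\quad(uv\in E).
$$
This is the \emph{quantum chromatic number} in the commuting-operator model. It is the least $k$ for which two separated players who share an entangled state can always convince a referee that they hold a $k$-coloring~\cite{CMNSW,PSSTW}.

\begin{theorem}\label{thm:quantum}
For every $\e>0$ and every sufficiently large fixed $d$, with probability tending to $1$ as $n\to\infty$,
$$
\left(\tfrac12-\e\right)\sqrt d\;\le\;\qc(G(n,d/n))\;\le\;(2+\e)\sqrt d .
$$
\end{theorem}

The upper bound does not in fact require randomness.

\begin{theorem}\label{thm:girth}
Every graph with maximum degree $\Delta$ and girth at least $36$ satisfies $\qc(G)\le(2+o(1))\sqrt\Delta$, where $o(1)\to0$ as $\Delta\to\infty$.
\end{theorem}

For ordinary colorings the corresponding bound is $(1+o(1))\Delta/\log\Delta$~\cite{Kim,Molloy}, and random graphs show that its order is correct.

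Lower bounds for refuting the colorability of sparse random graphs were first proved for resolution~\cite{BCMM}. Conneryd, de Rezende, Nordstr\"om, Pang and Risse~\cite{CRNPR} obtained linear degree lower bounds for polynomial calculus. Those bounds hold however large the constant $d$ is, so they concern systems that cannot reproduce the eigenvalue argument. For sums of squares, Banks, Kleinberg and Moore~\cite{BKM} analyzed degree two on random regular graphs. Evidence that efficient algorithms can do no better was given in~\cite{BBKMW}.

Higher degrees have been approached through pseudo-calibration, a method introduced for the planted clique problem~\cite{BHKKMP}. It gives lower bounds for independent sets when $d\ge\log^2n$~\cite{JPRTX} and for coloring $G(n,1/2)$~\cite{PX}. For constant $d$, Kothari, Potechin and Xu~\cite{KPX} showed that the degree $t$ relaxation of the independence number has value $\Omega(n/(t^4\sqrt d))$ when $t$ is fixed and $d$ is large. For constant $d$ we know of no earlier result, for either problem, in which the degree grows with $n$. Nor do we know of an earlier separation of $\qc$ from $\chi$ on random graphs.

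Our proof uses no random matrix estimates for the upper bounds. It starts from a familiar procedure: each vertex picks a tentative color and keeps it if no neighbor picked the same one. With independent choices this needs about $d/\log d$ colors. If the choices around each vertex are only \emph{pairwise} independent, then clashes can be made to occur in large bunches, and $O(\sqrt d)$ colors are enough. Pairwise independent constraints are known to be hard for sums of squares~\cite{KMOW}. We implement the procedure by attaching to each vertex a small system of linear equations over a finite field, in such a way that \emph{every} solution of that system supplies the vertex with a color.

Taken together the equations are inconsistent, since the graph has no such coloring. One counting inequality (Theorem~\ref{thm:count}) shows that a derivation of the contradiction can be neither small nor planar. The first fact yields a pseudo-coloring by the argument of Grigoriev~\cite{Gri} and Schoenebeck~\cite{Sch}. Reductions from linear systems were used earlier for worst-case coloring by Tulsiani~\cite{Tul}, and for perfect matchings in random graphs by Austrin and Risse~\cite{AR}. The second fact yields a quantum coloring through the solution group of Cleve, Liu and Slofstra~\cite{CLS}. This use of planar diagrams is small cancellation theory~\cite{LS}, which Slofstra and Zhang~\cite{SZ} applied to the incidence systems of graphs. What is new here is the passage from colorings to equations.

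\section{Preliminaries}

We write w.h.p.\ for ``with probability tending to $1$ as $n\to\infty$''. The lower bounds in Theorems~\ref{thm:sos} and~\ref{thm:quantum} rest on a standard observation and a known estimate.

\begin{lemma}\label{lem:vector}
Let $G$ have at least one edge, and let $k$ be $\qc(G)$ or $\chi_t(G)$ with $t\ge2$. Then $k\ge2$, and there is a real positive semidefinite matrix $M$ with $M_{vv}=1$ for all $v$ and $M_{uv}=-1/(k-1)$ for all $uv\in E$.
\end{lemma}

\begin{proof}
Consider the matrix with entries $\sum_c\pE[(x_{u,c}-\frac1k)(x_{v,c}-\frac1k)]$. In the quantum case replace $\pE$ by the trace and $x_{v,c}$ by $P_{v,c}$. This matrix is real and positive semidefinite. Its entries are $1-1/k$ on the diagonal and $-1/k$ on the edges. Hence $k\ge2$, and we may divide by $1-1/k$.
\end{proof}

\begin{theorem}[Montanari and Sen~\cite{MS}]\label{thm:MS}
Let $\delta>0$ and let $d$ be fixed and sufficiently large. Let $A$ be the adjacency matrix of $G(n,d/n)$ and $J$ the all-ones matrix. Then w.h.p.\ $\langle\frac dnJ-A,M\rangle\le(2+\delta)n\sqrt d$ for every positive semidefinite $M$ with unit diagonal.
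\end{theorem}

Call a graph \emph{$D$-orientable} if it has an orientation with all in-degrees at most $D$. By Hakimi's theorem~\cite{Hak}, this holds if and only if every set of $s$ vertices spans at most $Ds$ edges. Call a graph \emph{$N$-sparse} if every set of $s\le N$ vertices spans at most $\frac{37}{36}s$ edges.

Given an integer $D\ge1$, let $q$ be the least odd prime with $q^2>2D$, let $\ell=\lceil\log_2(2D+1)\rceil$, and put
$$
\kappa(D)=2q+4\ell^2 .
$$
By the prime number theorem, $\kappa(D)=(2+o(1))\sqrt{2D}$ as $D\to\infty$. All our upper bounds come from the following deterministic statement.

\begin{proposition}\label{prop:main}
Let $G$ be $D$-orientable.
\begin{itemize}
\item[(a)] If $G$ is $N$-sparse, then $\chi_t(G)\le\kappa(D)$ for $2\le t\le N/(96(D+1))$.
\item[(b)] If $G$ has girth at least $36$, then $\qc(G)\le\kappa(D)$.
\end{itemize}
\end{proposition}

The properties of random graphs that we need are routine. They are proved in Section~\ref{sec:appendix}.

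\begin{lemma}\label{lem:random}
For every $\delta>0$ there is $d_0$ such that, for $d_0\le d\le n^{1/40}$, the graph $G=G(n,d/n)$ is w.h.p.\ $\lceil(1+\delta)d/2\rceil$-orientable and $(n/d^{38})$-sparse. If $d$ is fixed, then w.h.p.\ $G$ also has an independent set $U$ such that $G-U$ has girth at least $36$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:sos}, \ref{thm:quantum} and~\ref{thm:girth}]
Choose $\delta$ small in terms of $\e$, and let $d$ be large. The matrix $M$ of Lemma~\ref{lem:vector} satisfies $\langle\frac dnJ-A,M\rangle\ge2|E|/(k-1)$, and w.h.p.\ $2|E|\ge(1-\delta)dn$. Theorem~\ref{thm:MS} therefore gives $k-1\ge(1-\delta)\sqrt d/(2+\delta)$. This proves both lower bounds.

Now take $D=\lceil(1+\delta)d/2\rceil$ and $N=n/d^{38}$. Then $\kappa(D)+1\le(2+\e)\sqrt d$ and $96(D+1)\le d^2$. So Lemma~\ref{lem:random} and Proposition~\ref{prop:main}(a) give the upper bound in Theorem~\ref{thm:sos}. For Theorem~\ref{thm:quantum}, apply Proposition~\ref{prop:main}(b) to $G-U$ and give all of $U$ one further color. Theorem~\ref{thm:girth} follows because a graph of maximum degree $\Delta$ is $\lceil\Delta/2\rceil$-orientable.
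\end{proof}

It remains to prove Proposition~\ref{prop:main}. The next section sets up the linear equations, Section~\ref{sec:diagrams} studies what can be derived from them, and Section~\ref{sec:proof} builds the two kinds of coloring.

\section{Colorings and linear equations}\label{sec:equations}

Fix an orientation of $G$ with in-degrees at most $D$. Write $u\to v$ for an oriented edge, and put $N_v=\{v\}\cup\{u:u\to v\}$. Let $k=\kappa(D)$, and let $\F$ be the field with $q^2$ elements, which is a plane over its subfield $\F_q$.

Let $\gamma$ generate $\F^*$, so that $\gamma^{q+1}$ generates $\F_q^*$. Define
$$
\Theta=\left\{a\gamma^j:\ a\in\F_q^*,\ 0\le j<\tfrac{q+1}2\right\},\qquad \omega=\gamma^{(q+1)/2}.
$$
Comparing exponents of $\gamma$ modulo $q+1$, we see that
\begin{equation}\label{eq:theta}
|\Theta|=\tfrac12(q^2-1)\ge D,\qquad \Theta\cap\omega\Theta=\emptyset .
\end{equation}
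Give each edge $u\to v$ an element $\theta_{uv}\in\Theta$, so that edges entering the same vertex receive different elements.

Every vertex $v$ carries an unknown $w_v=(y_v,z_v)\in\F^2$. Let $\Lambda_v$ be the set of all $(w_u)_{u\in N_v}$ for which there exist $\lambda,\mu\in\F$ with
\begin{equation}\label{eq:system}
y_u=y_v+\theta_{uv}z_v,\qquad z_u=\lambda+\mu\theta_{uv}+\theta_{uv}^2\qquad\text{for all }u\to v .
\end{equation}
This is a nonempty affine space, parametrized by $(y_v,z_v,\lambda,\mu)\in\F^4$. We also write $w\in\Lambda_v$ for a vector $w\in(\F^2)^V$ whose restriction to $N_v$ lies in $\Lambda_v$.

The first equation in~\eqref{eq:system} will color $v$ unless $z_v=0$. The second makes these exceptions so scattered that a few extra colors dispose of them, in the manner of Linial's color reduction~\cite{Lin}.

\begin{lemma}\label{lem:palette}
There are maps $S_v$ from $\F^2$ to the subsets of $\{1,\dots,k\}$ such that, for every $v$ and every $w\in\Lambda_v$,
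$$
S_v(w_v)\not\subseteq\bigcup_{u\to v}S_u(w_u).
$$
\end{lemma}

\begin{proof}
Every subgraph of $G$ has average degree at most $2D$, so $G$ has a proper coloring with $2D+1$ colors. Write the color of $v$ as a binary string $\sigma(v)$ of length $\ell$.

Our $k$ colors are of two kinds. There are $2q$ \emph{main} colors, namely the additive cosets of $\F_q$ and of $\omega\F_q$ in $\F$. There are $4\ell^2$ \emph{spare} colors, namely the quadruples $(i,a,j,b)$ with $1\le i,j\le\ell$ and $a,b\in\{0,1\}$. The set $S_v(y,z)$ contains the two main colors $y+\F_q$ and $y+\omega\F_q$. If $z=0$, it also contains all spare colors $(i,\sigma_i(v),j,\sigma_j(v))$. It contains nothing else.

Let $w\in\Lambda_v$, and suppose first that $z_v\ne0$. All the differences $y_u-y_v$ with $u\to v$ lie in $\Theta z_v$. This set cannot meet both $\F_q$ and $\omega\F_q$. Indeed, it omits $0$ and is invariant under multiplication by $\F_q^*$, so it would then contain both $1$ and $\omega$. That would put $\omega/z_v$ in $\Theta\cap\omega\Theta$, contrary to~\eqref{eq:theta}. Hence one of the two main colors in $S_v(w_v)$ belongs to no $S_u(w_u)$.

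Suppose now that $z_v=0$. A monic quadratic has at most two roots, so at most two in-neighbors $u$ have $z_u=0$. Choose $i,j$ so that $\sigma(v)$ differs from the string of each of these in position $i$ or in position $j$. Then the spare color $(i,\sigma_i(v),j,\sigma_j(v))$ lies in $S_v(w_v)$ and in no $S_u(w_u)$.
\end{proof}

Let $c_v(w)$ be the least element of $S_v(w_v)\setminus\bigcup_{u\to v}S_u(w_u)$, or $1$ if this set is empty. It depends only on the unknowns in $N_v$. For every edge $u\to v$ we have
\begin{equation}\label{eq:proper}
c_u(w)\in S_u(w_u)\ \text{ if }w\in\Lambda_u,\qquad c_v(w)\notin S_u(w_u)\ \text{ if }w\in\Lambda_v .
\end{equation}
In particular, a point common to all the $\Lambda_v$ would give a proper $k$-coloring.

For $\alpha\in(\F^2)^V$ with $\alpha_u=(\xi_u,\eta_u)$, put $\alpha\cdot w=\sum_u(\xi_uy_u+\eta_uz_u)$, and let $|\alpha|$ be the number of $u$ with $\alpha_u\ne0$. We call $\alpha$ an \emph{equation at $v$} if it is supported in $N_v$ and $\alpha\cdot w$ is constant on $\Lambda_v$. The constant is denoted by $b_v(\alpha)$. The equations at $v$ form a vector space on which $b_v$ is linear. We need to know the equations with very small support.

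\begin{lemma}\label{lem:short}
Let $\alpha$ be a nonzero equation at $v$ with $|\alpha|\le2$. Then its support is $\{u,v\}$ for some $u\to v$, and $\eta_u=0$ while $\eta_v\ne0$.
\end{lemma}

\begin{proof}
Substitute~\eqref{eq:system} into $\alpha\cdot w$. The coefficients of $y_v,z_v,\lambda,\mu$ must vanish, so
$$
\xi_v+\sum\xi_u=0,\qquad\eta_v+\sum\theta_{uv}\xi_u=0,\qquad\sum\eta_u=0,\qquad\sum\theta_{uv}\eta_u=0,
$$
where the sums are over $u\to v$. At most two in-neighbors lie in the support, and their $\theta_{uv}$ are distinct. So the last two identities give $\eta_u=0$ for all $u\to v$. If $\alpha_v=0$, the first two give $\xi_u=0$ in the same way, and $\alpha=0$. If no in-neighbor lies in the support, they give $\alpha_v=0$. Thus the support is $\{u,v\}$ with $\xi_u\ne0$, and $\eta_v=-\theta_{uv}\xi_u\ne0$.
\end{proof}

\section{An inequality for diagrams}\label{sec:diagrams}

A linear combination of equations can be recorded as a graph that shows which terms cancel. It is useful to let the same vertex of $G$ appear many times in such a graph, because one inequality then serves for both parts of Proposition~\ref{prop:main}.

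\begin{definition}
A \emph{diagram} is a finite bipartite multigraph whose two classes of nodes are called \emph{checks} and \emph{variables}. Each node is labeled by a vertex of $G$, and each edge $e$ has a weight $\alpha_e\in\F^2$. Write $u(e)$ for the label of the variable on $e$. For each check, with label $v$ say, we require that $u(e)\in N_v$ for all edges $e$ at the check, and that the sum of $\alpha_e\cdot w_{u(e)}$ over these edges is constant on $\Lambda_v$.

The \emph{value} of the diagram is the sum of these constants over all checks. A variable is \emph{balanced} if the weights of its edges sum to zero. A diagram is \emph{reduced} if it has no isolated nodes, no zero weights, and no node of degree two whose edges lead to equally labeled nodes.
\end{definition}

\begin{theorem}\label{thm:count}
A reduced diagram with $m$ edges, $s$ nodes and $j$ unbalanced variables satisfies
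$$
m-s\;\ge\;\frac m{18}-\frac{2j}3 .
$$
\end{theorem}

Thus a diagram in which most terms cancel has many independent cycles. We draw two consequences. A \emph{derivation} is a family $\rho=(\rho_v)_{v\in V}$, where $\rho_v$ is an equation at $v$. Put
$$
\partial\rho=\sum_v\rho_v,\qquad b(\rho)=\sum_vb_v(\rho_v),\qquad\|\rho\|=\sum_v|\rho_v| .
$$
The first two of these are linear in $\rho$, and the third is subadditive.

\begin{lemma}\label{lem:small}
If $G$ is $N$-sparse and $\|\rho\|\le N/2$, then $\|\rho\|\le24\,|\partial\rho|$.
\end{lemma}

\begin{lemma}\label{lem:planar}
If $G$ has girth at least $36$, then every planar diagram in which all variables are balanced has value $0$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:count}}

Call a node \emph{special} if it has degree at least three or is an unbalanced variable. Every other node has degree exactly two. Indeed, a balanced variable cannot have degree one because weights are nonzero, and a check cannot have degree one by Lemma~\ref{lem:short}. Let $\Sigma$ be the sum of the degrees of the special nodes. It counts the pairs consisting of a special node and an edge at that node.

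We assign such a pair to each nonspecial check $C$. Let $v$ be the label of $C$. Its two neighbors have different labels. By Lemma~\ref{lem:short}, one of them, $Y$, has label $v$, and the weight of $CY$ has nonzero second coordinate. If $Y$ is special, assign to $C$ the pair $(Y,CY)$.

Otherwise $Y$ is balanced and has degree two. Its other neighbor $C'$ has a label $v'\ne v$, and the weight of $C'Y$ also has nonzero second coordinate. The check $C'$ must be special. If it were not, Lemma~\ref{lem:short} would force this coordinate to vanish, since the label of $Y$ is not $v'$. Assign to $C$ the pair $(C',C'Y)$.

In both cases $C$ can be recovered from its pair. So there are at most $\Sigma$ nonspecial checks. Counting edges at their checks gives $m\le\Sigma+2\Sigma$.

Finally, $g-2\ge g/3$ for $g\ge3$, and $g-2\ge g/3-4/3$ for $g\ge1$. Therefore
$$
2(m-s)=\sum_{Z\text{ special}}(\deg Z-2)\;\ge\;\frac\Sigma3-\frac{4j}3\;\ge\;\frac m9-\frac{4j}3 . \qquad\qed
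$$

\subsection{Proof of Lemma~\ref{lem:small}}

Form a diagram with one check for each $v$ such that $\rho_v\ne0$, and one variable for each $u$ in the support of some $\rho_v$. Join the check $v$ to the variable $u$, with weight $(\rho_v)_u$, whenever this weight is nonzero. The diagram is reduced. It has $m=\|\rho\|$ edges and $j=|\partial\rho|$ unbalanced variables.

Let $s$ be its number of nodes and $T$ its set of labels, so that $|T|\le s\le2m\le N$. Exactly $s-|T|$ labels occur twice, so at most $s-|T|$ edges join two nodes with the same label. The other edges correspond to distinct edges of $G[T]$. By sparsity,
$$
m-s\;\le\;|E(G[T])|-|T|\;\le\;s/36 .
$$
Whether $s\le m$ or $s>m$, it follows that $m-s\le m/36$. Theorem~\ref{thm:count} now gives $m/36\le2j/3$. \qed

\subsection{Proof of Lemma~\ref{lem:planar}}

Take a counterexample with the fewest edges and draw it in the plane. Passing to a component of nonzero value, we may assume that it is connected. It has no zero weights, since such edges could be deleted. As in the proof of Theorem~\ref{thm:count}, all degrees are then at least two.

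Suppose that two edges which are consecutive around some node lead to nodes $Z,Z'$ with the same label. If $Z\ne Z'$, draw a curve from $Z$ to $Z'$ alongside these two edges and contract it. Merging two balanced variables, or two checks, with the same label gives again a diagram of the same value with all variables balanced. In either case the two edges are now parallel, and we replace them by one edge carrying the sum of their weights. This is a smaller planar counterexample. So there is no such pair of edges, and in particular the diagram is reduced.

Let $I$ be the bipartite graph with one check and one variable for each vertex of $G$, in which the check $v$ is adjacent to the variable $u$ when $u\in N_v$. Contracting the matching formed by the edges with $u=v$ turns $I$ into $G$. It turns any cycle of $I$ into a nonempty closed trail of $G$. Hence $I$ has girth at least $36$.

By the previous paragraph but one, the labels map the boundary of each face to a closed walk in $I$ that never backtracks. So every face has length at least $36$, and there are at most $m/18$ faces. Euler's formula gives $m-s\le m/18-2$. This contradicts Theorem~\ref{thm:count} with $j=0$. \qed

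\section{Proof of Proposition~\ref{prop:main}}\label{sec:proof}

Fix a nontrivial additive character $\psi$ of $\F$, and put $\psi_\alpha(w)=\psi(\alpha\cdot w)$. These functions form a basis of the complex functions on $(\F^2)^V$. The functions of the unknowns in a set $U$ are spanned by those $\psi_\alpha$ with $\alpha$ supported in $U$.

\subsection{The pseudo-coloring}

Let $r=N/96$, so that $t(D+1)\le r$. Call $\alpha$ \emph{derivable} if $|\alpha|\le r$ and $\alpha=\partial\rho$ for some derivation with $\|\rho\|\le N/4$. This derivation is unique, by Lemma~\ref{lem:small} applied to the difference of two of them. So we may write $b(\alpha)=b(\rho)$. We claim that
\begin{equation}\label{eq:closure}
\begin{gathered}
\text{if $\alpha,\alpha'$ are derivable and $|\alpha\pm\alpha'|\le r$, then}\\
\text{$\alpha\pm\alpha'$ is derivable and $b(\alpha\pm\alpha')=b(\alpha)\pm b(\alpha')$.}
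\end{gathered}
\end{equation}
Indeed, the corresponding derivations satisfy $\|\rho\pm\rho'\|\le N/2$, and Lemma~\ref{lem:small} improves this bound to $24r=N/4$.

On the span of the $\psi_\alpha$ with $|\alpha|\le r$, define a linear functional by
$$
\cL\psi_\alpha=\begin{cases}\psi(b(\alpha))&\text{if $\alpha$ is derivable,}\\0&\text{otherwise.}\end{cases}
$$
Then $\cL1=1$ and $\cL\bar f=\overline{\cL f}$. We verify two further properties.

First, let $f=\sum_{|\alpha|\le r/2}a_\alpha\psi_\alpha$. On the vectors with $|\alpha|\le r/2$, the relation ``$\alpha-\alpha'$ is derivable'' is an equivalence relation, by~\eqref{eq:closure}. Choose a representative $\alpha_K$ in each class $K$. For $\alpha,\alpha'\in K$ we have $b(\alpha-\alpha')=b(\alpha-\alpha_K)-b(\alpha'-\alpha_K)$. Hence
\begin{equation}\label{eq:positive}
\cL|f|^2=\sum_K\Big|\sum_{\alpha\in K}a_\alpha\,\psi(b(\alpha-\alpha_K))\Big|^2\ge0 .
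\end{equation}

Second, let $N_v\subseteq U$ with $|U|\le r$. Every equation $\beta$ at $v$ is derivable, with $b(\beta)=b_v(\beta)$. If $\alpha$ is supported in $U$, then by~\eqref{eq:closure} the vectors $\alpha$ and $\alpha+\beta$ are both derivable or both not. In either case $\cL\psi_{\alpha+\beta}=\psi(b_v(\beta))\,\cL\psi_\alpha$. An affine space is the solution set of its equations, so the indicator $\one_{\Lambda_v}$ is the average of $\overline{\psi(b_v(\beta))}\,\psi_\beta$ over all equations $\beta$ at $v$. It follows that
\begin{equation}\label{eq:ideal}
\cL[f\one_{\Lambda_v}]=\cL f\qquad\text{for every function $f$ of the unknowns in $U$.}
\end{equation}

Given a real polynomial $p$ of degree at most $t$, let $p^*$ be the function of $w$ obtained by substituting $x_{v,c}=\one[c_v(w)=c]$. Each monomial becomes a function of at most $t(D+1)\le r$ of the unknowns $w_u$. So we may define $\pE p=\cL p^*$. This functional is real and $\pE1=1$. If $\deg p\le t/2$, then~\eqref{eq:positive} applies to $p^*$, and $\pE[p^2]\ge0$.

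The first three polynomials in~\eqref{eq:axioms} become identically zero under the substitution. For the fourth, let $uv\in E$, let $g$ be a monomial of degree at most $t-2$, and put $f=(g\,x_{u,c}x_{v,c})^*$. This is a function of the unknowns in a set of size at most $r$ that contains $N_u\cup N_v$. By~\eqref{eq:proper} it vanishes when $w\in\Lambda_u$ and $w\in\Lambda_v$. Applying~\eqref{eq:ideal} twice gives
$$
\cL f=\cL[f\one_{\Lambda_u}\one_{\Lambda_v}]=0 .
$$
Thus $\pE$ is a pseudo-coloring of degree $t$ with $k$ colors, which proves (a). \qed

\subsection{The quantum coloring}

Let $F$ be the free product of copies of the additive group $\F^2$, one for each vertex of $G$. We call the element $\alpha$ of the $u$th factor a \emph{letter}, and write it $(u,\alpha)$. A \emph{relator at $v$} is a word $R=(u_1,\alpha_1)\cdots(u_m,\alpha_m)$, with all $u_i\in N_v$, such that $\sum_i\alpha_i\cdot w_{u_i}$ is constant on $\Lambda_v$. Denote the constant by $b_v(R)$. Let $\Gamma$ be the quotient of $\F\times F$ by the normal subgroup generated by all the elements $(-b_v(R),R)$.

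\begin{lemma}\label{lem:embed}
If $G$ has girth at least $36$, then the central subgroup $\F$ embeds in $\Gamma$.
\end{lemma}

\begin{proof}
Suppose that $b\in\F$ is trivial in $\Gamma$. The set of elements $(-b_v(R),R)$ is closed under inversion. So there are relators $R_i$, at vertices $v_i$, and words $g_i$ such that
$$
W=\prod_ig_iR_ig_i^{-1}\ \text{ is trivial in }F,\qquad\sum_ib_{v_i}(R_i)=-b .
$$
Here $g_i^{-1}$ is the word $g_i$ reversed, with its letters negated. We turn this identity into a planar diagram.

Place the letters of $W$ in order along a horizontal line. Above the line, draw for each $i$ a check with label $v_i$. Join it to each letter $(u,\alpha)$ of $R_i$ by an edge of weight $\alpha$. Over this check, draw nested arcs joining each letter of $g_i$ to the corresponding letter of $g_i^{-1}$.

By the normal form theorem for free products, a nonempty word that is trivial in $F$ has a nonempty run of consecutive letters from one factor with sum zero. Removing such runs one after another partitions the letters of $W$ into noncrossing classes. Each class lies in one factor and has sum zero. Below the line, join successive letters of each class by arcs, without crossings.

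Now contract each connected component of the graph formed by the letters and all the arcs. Its letters come from a single factor, say the $u$th, and we regard it as a variable with label $u$. The component is a union of classes, so its letters sum to zero. Those that come from the $g_i^{\pm1}$ cancel in pairs, so those that come from the $R_i$ also sum to zero. Hence the variable is balanced. We have obtained a planar diagram of value $-b$, and Lemma~\ref{lem:planar} gives $b=0$.
\end{proof}

Let $g\mapsto T_g$ be the left regular representation of $\Gamma$, and let $\tau$ be the canonical trace on the $C^*$-algebra that it generates. The operator
$$
\Pi=q^{-2}\sum_{b\in\F}\overline{\psi(b)}\,T_b
$$
is a central projection with $T_b\Pi=\psi(b)\Pi$. By Lemma~\ref{lem:embed}, $\tau(\Pi)=q^{-2}$. So the multiples of $\Pi$ in this algebra form a $C^*$-algebra $\mathcal A$ with unit $\Pi$ and tracial state $q^2\tau$.

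Fix $v$, and consider the product of $\F$ with the subgroup of $F$ generated by the factors in $N_v$. It maps onto the additive group of affine functions $\Lambda_v\to\F$, by sending $b$ to the constant $b$ and $(u,\alpha)$ to $\alpha\cdot w_u$. The kernel consists exactly of the elements $(-b_v(R),R)$. We therefore obtain a homomorphism $\iota_v$ from the group of affine functions to $\Gamma$.

As $\phi$ runs over representatives of the affine functions modulo constants, the functions $\psi\circ\phi$ form a basis of the complex functions on $\Lambda_v$. Since $T_b\Pi=\psi(b)\Pi$, the formula
$$
\pi_v(\psi\circ\phi)=T_{\iota_v(\phi)}\Pi
$$
is consistent, and it defines a unital $*$-homomorphism $\pi_v$ from the functions on $\Lambda_v$ to $\mathcal A$. For $u\in N_v$ it sends $\psi(\alpha\cdot w_u)$ to $T_{(u,\alpha)}\Pi$, which does not depend on $v$. So $\pi_u$ and $\pi_v$ agree on all functions of $w_u$.

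Define $P_{v,c}=\pi_v(\one[c_v(w)=c])$. These are projections, and $\sum_cP_{v,c}$ is the unit of $\mathcal A$. For an edge $u\to v$ and a color $c$, put
$$
Q=\pi_u(\one[c\in S_u(w_u)])=\pi_v(\one[c\in S_u(w_u)]).
$$
The two halves of~\eqref{eq:proper} say that $P_{u,c}=P_{u,c}Q$ and $QP_{v,c}=0$. Hence $P_{u,c}P_{v,c}=0$, and taking adjoints gives $P_{v,c}P_{u,c}=0$. This proves (b). \qed

\medskip\noindent\emph{Remark.} The constants in the upper and lower bounds differ by a factor of $4$, and we have not determined the true constant in either theorem. Also, the algebra $\mathcal A$ may be infinite-dimensional. If $\F$ embeds in a finite quotient of $\Gamma$, the same construction produces matrices, and so bounds the finite-dimensional quantum chromatic number as well. We do not know whether such a quotient exists.

\section{Appendix: Proof of Lemma~\ref{lem:random}}\label{sec:appendix}

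We begin with orientability. Fix a set of $s$ vertices and put $y=s/n$. The number of edges it spans is binomial, with mean at most $dsy/2$. By the Chernoff bound, this number reaches $m=(1+\delta)ds/2$ with probability at most $(xe^{1-x})^m$, where $x=y/(1+\delta)$.

The ratio $\log(xe^{1-x})/\log(y/e)$ is continuous and positive for $0<y\le1$, and it tends to $1$ as $y\to0$. So it is at least some $a=a(\delta)>0$. If $ad\ge4$, the probability above is at most $(y/e)^{2s}$. There are at most $(e/y)^s$ sets of size $s$, and $\sum_{s=1}^n(s/(en))^s=o(1)$. Hakimi's theorem now gives the orientation.

For sparsity, let $s\le n/d^{38}$ and $m=\lceil37s/36\rceil$. The expected number of sets of $s$ vertices that span at least $m$ edges is at most
$$
\binom ns\binom{\binom s2}m\left(\frac dn\right)^m\le\left(\frac{en}s\right)^s\left(\frac{esd}{2n}\right)^{37s/36}\le\left[4\left(\frac{d^{37}s}n\right)^{1/36}\right]^s .
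$$
The expression in square brackets is at most $4d^{-1/36}$, which is at most $1/2$ for large $d$. For each fixed $s$ it tends to $0$, because $d\le n^{1/40}$. So the sum over $s$ tends to $0$.

Finally, let $d$ be fixed. The expected number of sets of at most $70$ vertices that span more edges than vertices is $O(1/n)$, so w.h.p.\ there are none. Let $U$ be a minimal set of vertices meeting every cycle of length at most $35$. Each $u\in U$ lies on such a cycle $C_u$ that contains no other vertex of $U$. Suppose that $u,u'\in U$ are adjacent. Then $C_u$, $C_{u'}$ and the edge $uu'$ form a connected graph on at most $70$ vertices with two distinct cycles. Such a graph has more edges than vertices, a contradiction. Hence $U$ is independent. \qed

\begin{thebibliography}{99}\small
\bibitem{AN} D. Achlioptas and A. Naor, The two possible values of the chromatic number of a random graph, \emph{Ann. of Math.} 162 (2005), 1335--1351.
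\bibitem{AH} A. Atserias and T. Hakoniemi, Size-degree trade-offs for sums-of-squares and Positivstellensatz proofs, \emph{Proc. CCC} 2019.
\bibitem{AR} P. Austrin and K. Risse, Perfect matching in random graphs is as hard as Tseitin, \emph{Proc. SODA} 2022.
\bibitem{BBKMW} A. Bandeira, J. Banks, D. Kunisky, C. Moore and A. Wein, Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs, \emph{Proc. COLT} 2021.
\bibitem{BKM} J. Banks, R. Kleinberg and C. Moore, The Lov\'asz theta function for random regular graphs and community detection in the hard regime, \emph{SIAM J. Comput.} 48 (2019).
\bibitem{BHKKMP} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra and A. Potechin, A nearly tight sum-of-squares lower bound for the planted clique problem, \emph{SIAM J. Comput.} 48 (2019).
\bibitem{BCMM} P. Beame, J. Culberson, D. Mitchell and C. Moore, The resolution complexity of random graph $k$-colorability, \emph{Discrete Appl. Math.} 153 (2005).
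\bibitem{CMNSW} P. Cameron, A. Montanaro, M. Newman, S. Severini and A. Winter, On the quantum chromatic number of a graph, \emph{Electron. J. Combin.} 14 (2007).
\bibitem{CLS} R. Cleve, L. Liu and W. Slofstra, Perfect commuting-operator strategies for linear system games, \emph{J. Math. Phys.} 58 (2017).
\bibitem{CO} A. Coja-Oghlan, The Lov\'asz number of random graphs, \emph{Combin. Probab. Comput.} 14 (2005).
\bibitem{CRNPR} J. Conneryd, S. de Rezende, J. Nordstr\"om, S. Pang and K. Risse, Graph colouring is hard on average for polynomial calculus and Nullstellensatz, \emph{Proc. FOCS} 2023.
\bibitem{Gri} D. Grigoriev, Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity, \emph{Theoret. Comput. Sci.} 259 (2001).
\bibitem{Hak} S. L. Hakimi, On the degrees of the vertices of a directed graph, \emph{J. Franklin Inst.} 279 (1965).
\bibitem{JPRTX} C. Jones, A. Potechin, G. Rajendran, M. Tulsiani and J. Xu, Sum-of-squares lower bounds for sparse independent set, \emph{Proc. FOCS} 2021.
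\bibitem{Kim} J. H. Kim, On Brooks' theorem for sparse graphs, \emph{Combin. Probab. Comput.} 4 (1995).
\bibitem{KMOW} P. Kothari, R. Mori, R. O'Donnell and D. Witmer, Sum of squares lower bounds for refuting any CSP, \emph{Proc. STOC} 2017.
\bibitem{KPX} P. Kothari, A. Potechin and J. Xu, Sum-of-squares lower bounds for independent set on ultra-sparse random graphs, \emph{Proc. STOC} 2024.
\bibitem{Lin} N. Linial, Locality in distributed graph algorithms, \emph{SIAM J. Comput.} 21 (1992).
\bibitem{LS} R. Lyndon and P. Schupp, \emph{Combinatorial Group Theory}, Springer, 1977.
\bibitem{Molloy} M. Molloy, The list chromatic number of graphs with small clique number, \emph{J. Combin. Theory Ser. B} 134 (2019).
\bibitem{MS} A. Montanari and S. Sen, Semidefinite programs on sparse random graphs and their application to community detection, \emph{Proc. STOC} 2016.
\bibitem{PSSTW} V. Paulsen, S. Severini, D. Stahlke, I. Todorov and A. Winter, Estimating quantum chromatic numbers, \emph{J. Funct. Anal.} 270 (2016).
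\bibitem{PX} A. Potechin and J. Xu, Sum-of-squares lower bounds for coloring random graphs, \emph{Proc. STOC} 2025.
\bibitem{Sch} G. Schoenebeck, Linear level Lasserre lower bounds for certain $k$-CSPs, \emph{Proc. FOCS} 2008.
\bibitem{SZ} W. Slofstra and L.-M. Zhang, Operator solutions of linear systems and small cancellation, preprint, 2024.
\bibitem{Tul} M. Tulsiani, CSP gaps and reductions in the Lasserre hierarchy, \emph{Proc. STOC} 2009.
\end{thebibliography}

\end{document}
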